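\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ve}{\varepsilon}
\newcommand{\heading}[1]{\medskip\noindent\textbf{#1}}

\title[Smoothness of invariant sections]{Smoothness of invariant sections for generic partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a $C^\infty$-generic diffeomorphism in a $C^1$-open and dense set of partially hyperbolic diffeomorphisms, we show that continuous solutions of the cohomological equation with smooth data are smooth. There is no bunching assumption and the center can have any dimension. The result extends to nonlinear equations, and in particular to conjugacies which are smooth along the strong foliations.
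\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a smooth partially hyperbolic diffeomorphism of a closed manifold $M$, and let $u$ be a continuous solution of the cohomological equation $u\circ f-u=\phi$, with $\phi$ smooth. Then $u$ is smooth along the strong stable and strong unstable foliations. If $f$ is accessible, one expects $u$ to be smooth on $M$. Existing results of this kind require either smooth strong foliations, or a bunching condition for each derivative of $u$. We remove both requirements for generic $f$.

The main result, Theorem~\ref{thm:main}, has two hypotheses. One is accessibility. The other is a non-degeneracy condition at a single periodic point, which is generic by Theorem~\ref{thm:generic}. We need neither dynamical coherence nor an invariant volume, and the equation may be nonlinear.

We do not decide whether \emph{every} accessible diffeomorphism has this regularity property. Our argument needs a periodic point, and the set of diffeomorphisms that it covers is shown to be residual rather than open.

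\heading{Templates at a periodic point.}
Along the strong stable leaf of a periodic point $p$, the slope of $E^u$ in the center direction is a continuous function, called a template. Similarly, $E^s$ has a template along the strong unstable leaf. We find a linear dilation at $p$ under which the strong foliations converge to a model built from the two templates. The model is invariant under center translations, however irregular the actual holonomies are. This uses only the inequalities in the definition of partial hyperbolicity, and it replaces bunching. If the templates are nowhere affine, we deduce that any function which is smooth along the two foliations has a Taylor expansion of infinite order at $p$ (Theorem~\ref{thm:local}).

\heading{Propagation along leaves.}
The equation enters only in the second half of the proof. We use it to carry Taylor expansions of infinite order along strong leaves (Theorem~\ref{thm:propagation}). By accessibility, they reach every point of $M$.

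\heading{Relation to other works.}
For Anosov systems, smoothness of $u$ is due to de la Llave, Marco, and Moriy\'on \cite{LMM}, and it also follows from Journ\'e's lemma \cite{Jou}. Katok and Kononenko \cite{KK} treated partially hyperbolic systems whose strong bundles are smooth and bracket generating.

The closest result is that of Wilkinson \cite[Thm.~A]{Wil}, who proved that $u$ is $C^r$ when $f$ is accessible and strongly $r$-bunched. To obtain $C^\infty$ in this way one needs bunching of every order, which forces the center eigenvalues at all periodic points to have modulus $1$. Thus none of the diffeomorphisms treated here is bunched of every order, and they need not even be center bunched. Without accessibility, there are continuous non-smooth solutions \cite{Dol} and finitely smooth conjugacies \cite{dlL}.

Templates come from the work of Tsujii and Zhang \cite{TZ}, and were developed for partially hyperbolic systems by Eskin, Potrie, and Zhang \cite{EPZ}. That the eigenvalues at a periodic point decide which of the two templates dominates is familiar from the period expansions in \cite{GLRH,GL}. Our passage from the model to Taylor expansions is a compactness argument of the kind used by Avellaneda and Lin \cite{AL}. Lefeuvre and Potrie \cite{LP} propagate regularity \emph{within} unstable leaves. In Theorem~\ref{thm:propagation} that regularity is assumed, and we propagate regularity in all directions.

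\heading{Applications.}
For the diffeomorphisms considered here, the space of smooth coboundaries is closed; that is, $f$ is $C^\infty$ cohomologically stable. If in addition $E^s$ and $E^u$ are one-dimensional, every $C^1$ conjugacy from $f$ to another smooth diffeomorphism is smooth. See Corollary~\ref{cor:applications}.

\section{Assumptions and results}

We describe the class of equations in \S\ref{ssec:setting} and the condition on the periodic point in \S\ref{ssec:templates}. The results are stated in \S\ref{ssec:main}.

\subsection{Assumptions on the diffeomorphism and the section}\label{ssec:setting}

Throughout, smooth means $C^\infty$, and $M$ is a closed connected Riemannian manifold of dimension $d$. A smooth diffeomorphism $f$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles, and $N\ge1$, such that
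\[
|Df^Ne^s|<\min(1,|Df^Ne^c|)\le\max(1,|Df^Ne^c|)<|Df^Ne^u|
\]
for all $x\in M$ and all unit vectors $e^\bullet\in E^\bullet(x)$. We fix the dimensions of the three bundles.

The bundles $E^s,E^u$ are tangent to continuous foliations $\cW^s,\cW^u$, whose local leaves are smooth and vary continuously in the $C^\infty$ topology \cite{HPS}. Stable and unstable leaves always mean leaves of these foliations. We call $f$ \emph{accessible} if any two points are joined by a finite concatenation of paths, called legs, each contained in such a leaf.

\begin{definition}[Leafwise smooth invariant sections]
A continuous map $v\colon M\to\R^m$ is \emph{leafwise smooth} if its restrictions to the leaves of $\cW^s$ and $\cW^u$ are smooth, with derivatives of each order bounded uniformly on $M$. It is an \emph{invariant section} if there are smooth maps $\Phi^\pm\colon M\times\R^m\to\R^m$ such that
\[
v(f^{\pm1}x)=\Phi^\pm(x,v(x))\qquad\text{for all }x\in M.
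\]
\end{definition}

Since $v$ is bounded, we may take $\Phi^\pm$ compactly supported. An invariant section for $f$ is also one for every iterate of $f$.

\subsection{Normal forms and templates}\label{ssec:templates}

Let $p$ be a hyperbolic fixed point of an iterate $F=f^\ell$. Put $L=DF(p)$, and let $\lambda_1,\dots,\lambda_d$ be its eigenvalues. When working at $p$, we write $E^\bullet$ for $E^\bullet(p)$.

Let $\nu<1$ be the largest modulus of an eigenvalue on $E^s$, and let $\mu>1$ be the smallest modulus on $E^u$. Let $E^s_*\subset E^s$ and $E^u_*\subset E^u$ be the real invariant subspaces corresponding to these two moduli. The moduli on $E^c$ lie in $(\nu,\mu)$. Our first condition is:
\begin{itemize}
\item[(NR)] If $\lambda_j=\lambda_1^{a_1}\cdots\lambda_d^{a_d}$ with integers $a_i\ge0$, then $a_j\ge1$. Moreover, no eigenvalue on $E^c$ has modulus $\mu\nu$.
\end{itemize}
Under (NR) the eigenvalues are distinct. We split $E^c=C^+\oplus C^-$, where the moduli on $C^+$ are larger than $\mu\nu$ and those on $C^-$ are smaller. Let $\pi^\pm$ be the two projections.

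\subsubsection{Normal form}
Use complex eigencoordinates for $L$. By (NR), a resonant monomial in the $j$-th component is $z_j$ times an $L$-invariant monomial. The ideal generated by the nonconstant $L$-invariant monomials is generated by finitely many of them, say $\chi_i$.

Recall the Sternberg--Chen theorem \cite{Chen}: formally conjugate smooth germs at a hyperbolic fixed point are smoothly conjugate. Together with the Poincar\'e--Dulac normal form and Borel's lemma, it gives a smooth chart from a neighborhood of $0\in T_pM$ to $M$, tangent to the identity, in which
\begin{equation}\label{eq:normal}
F(z)=L\Bigl(z+\operatorname{Re}\sum_i\chi_i(z)N_i(z)z\Bigr).
\end{equation}
Here the $N_i(z)$ are complex matrices which commute with $L$ and depend smoothly on $z$. If there are no invariant monomials, $F$ is linear in this chart.

\subsubsection{Templates}
Write $z=(\sigma,c,t)\in E^s\oplus E^c\oplus E^u$. The $\sigma$-plane and the $t$-plane are invariant, and are the local stable and unstable leaves of $p$. For small $\sigma$, the unstable space at $(\sigma,0,0)$ is the graph of a linear map $E^u\to E^s\oplus E^c$. Denote its center component by
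\[
\Theta^u(\sigma)\colon E^u\to E^c.
\]
Define $\Theta^s(t)\colon E^s\to E^c$ in the same way from the stable space at $(0,0,t)$. These two continuous functions are the \emph{templates}. Our second condition is:
\begin{itemize}
\item[(ND)] For all nonzero linear functionals $\xi^\pm$ on $C^\pm$, the maps
\[
\sigma\mapsto\xi^+\pi^+\Theta^u(\sigma)|_{E^u_*},\qquad
t\mapsto\xi^-\pi^-\Theta^s(t)|_{E^s_*}
\]
are not affine on any nonempty open subset of a fixed neighborhood of $0$.
\end{itemize}
If $C^+$ or $C^-$ is zero, the corresponding half of (ND) is vacuous.

\begin{definition}[Non-degenerate periodic point]
A hyperbolic periodic point is \emph{non-degenerate} if (NR) and (ND) hold for some $\ell$ and some chart as in \eqref{eq:normal}.
\end{definition}

\subsection{Main Theorem}\label{ssec:main}

\begin{theorem}[Smoothness of invariant sections]\label{thm:main}
Let $f$ be a smooth accessible partially hyperbolic diffeomorphism with a non-degenerate periodic point. Then every H\"older continuous, leafwise smooth invariant section is smooth.
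\end{theorem}

\begin{theorem}[Genericity]\label{thm:generic}
Let $\mathcal{PH}$ be the space of all smooth partially hyperbolic diffeomorphisms of $M$, or of those preserving a given smooth volume. Let $\mathcal P\subset\mathcal{PH}$ be the open set of those with a hyperbolic periodic point. Then the diffeomorphisms with a non-degenerate periodic point contain a $C^\infty$-residual subset of $\mathcal P$.

In particular, there is a $C^1$-open and $C^1$-dense set $\mathcal U\subset\mathcal{PH}$ such that Theorem~\ref{thm:main} applies to a $C^\infty$-residual subset of $\mathcal U$.
\end{theorem}

\begin{corollary}[Coboundaries and conjugacies]\label{cor:applications}
Let $f$ be as in Theorem~\ref{thm:main}.
\begin{itemize}
\item[\rm(i)] If $u\colon M\to\R$ is continuous and $u\circ f-u$ is smooth, then $u$ is smooth.
\item[\rm(ii)] The space $\{u\circ f-u: u\in C^\infty(M)\}$ is closed in $C^\infty(M)$.
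\item[\rm(iii)] Suppose $h\circ f=g\circ h$, where $g$ is a smooth diffeomorphism of a closed manifold. If $h$ is H\"older and leafwise smooth, then $h$ is smooth. This applies whenever $\dim E^s=\dim E^u=1$ and $h$ is a $C^1$ diffeomorphism.
\end{itemize}
\end{corollary}

\begin{proof}
We use parts I and II of \cite[Thm.~A]{Wil}, which hold for every accessible $f$ and H\"older $\phi$. They state that $\phi=u\circ f-u+\mathrm{const}$ has a continuous solution if and only if all periodic cycle functionals vanish on $\phi$, and that continuous solutions are H\"older. These functionals are linear and continuous on $C^\infty(M)$.

For (i), put $\phi=u\circ f-u$. If $y\in\cW^s(x)$, then
\[
u(y)-u(x)=\sum_{n\ge0}\bigl(\phi(f^nx)-\phi(f^ny)\bigr).
\]
The derivatives of $f^n$ along stable leaves, of every order, decay exponentially, so the series can be differentiated term by term. The same argument applies to $\cW^u$. Hence $u$ is a H\"older, leafwise smooth invariant section.

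By (i), the space in (ii) is the common kernel of the periodic cycle functionals and of one invariant probability measure. It is therefore closed.

For (iii), embed the target in $\R^m$ and let $\Phi^\pm$ extend $g^{\pm1}$. If $h$ is a $C^1$ diffeomorphism, then $g$ is partially hyperbolic and $h$ maps strong leaves to strong leaves. One-dimensional strong leaves carry uniformly smooth non-stationary linearizations, which are unique in the $C^1$ class \cite{KL}. In these coordinates $h$ is linear along leaves, with bounded slope, so it is leafwise smooth.
\end{proof}

\section{Formal smoothness}

\subsection{Main statements}
For $x\in M$, set
\[
e_D(x,r)=\inf_{\deg P\le D}\ \sup_{|z|\le r}|v(\exp_xz)-P(z)|,
\]
where $P$ runs over polynomials on $T_xM$.

\begin{definition}[Formal smoothness]
The map $v$ is \emph{formally smooth} on a set $X\subset M$ if for every $K$ there are $D$ and $C$ such that $e_D(x,r)\le Cr^K$ for all $x\in X$ and $0<r\le1$.
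\end{definition}

By Lemma~\ref{lem:taylor}, this means that $v$ has Taylor expansions of every order at the points of $X$, with uniform bounds. In particular, the notion does not depend on the charts.

\begin{theorem}[Taylor expansion at the periodic point]\label{thm:local}
Every leafwise smooth map is formally smooth at every non-degenerate periodic point.
\end{theorem}

\begin{theorem}[Propagation]\label{thm:propagation}
There is $\rho>0$, depending only on $f$, with the following property. Let $v$ be a H\"older, leafwise smooth invariant section which is formally smooth on $X$. Then $v$ is formally smooth on the union of the stable and unstable discs of radius $\rho$ centered at points of $X$.
\end{theorem}

These are proved in Sections~\ref{sec:blowup} and~\ref{sec:propagation}. We first deduce the main theorem from them.

\subsection{Proof of Theorem~\ref{thm:main}}
Let $p$ be the non-degenerate periodic point. Let $X_N$ be the compact set of points reached from $p$ by at most $N$ legs of length at most $\rho$. By the two theorems, $v$ is formally smooth on each $X_N$.

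By accessibility and Baire's theorem, some $X_N$ contains a nonempty open set $O$. Any point of $M$ is joined to $O$ by finitely many legs of length less than $\rho$. By continuity of the foliations, all nearby points are joined to $O$ by the same number of such legs. Compactness gives $M=X_{N'}$ for some $N'$, and Lemma~\ref{lem:taylor} shows that $v$ is smooth.\qed

\section{Blow-up at a periodic point}\label{sec:blowup}

In this section we prove Theorem~\ref{thm:local}. We work in the chart \eqref{eq:normal} and may assume that $v$ is real-valued. Choose an inner product for which the invariant lines and planes of $L$ associated with its real eigenvalues and conjugate pairs are orthogonal, and $L$ is conformal on each. Let $U$ be a sufficiently small open ball centered at $0$.

\subsection{The dilation and the models}
Define a linear map $\delta$ by the first row of the table below, and put $\Lambda_{n,j}=L^j\delta^n$ for $|j|\le n$.
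\[
\begin{array}{c|cccc}
 & E^s & C^+ & C^- & E^u\\ \hline
\delta & L & \mu^{-2}L & \nu^2L^{-1} & L^{-1}\\
\Lambda_{n,-n} & \Id & \mu^{-2n} & \nu^{2n}L^{-2n} & L^{-2n}\\
\Lambda_{n,n} & L^{2n} & \mu^{-2n}L^{2n} & \nu^{2n} & \Id
\end{array}
\]
Since the center moduli lie in $(\nu,\mu)$, we have $\|\delta\|<1$. For the same reason, $\Lambda_{n,-n}$ and $\Lambda_{n,n}$ have norm $1$ and converge to the projections onto $E^s$ and $E^u$ respectively. On each eigenspace the norm of $\Lambda_{n,j}$ is monotone in $j$, so $\|\Lambda_{n,j}\|\le1$.

Let $\mathcal K$ be the set of limit points of the bounded sequence
\begin{equation}\label{eq:rotations}
\bigl(\mu^{2n}L^{-2n}|_{E^u},\ \nu^{-2n}L^{2n}|_{E^s}\bigr).
\end{equation}
It is compact. If $(R,R')\in\mathcal K$, then $R$ has image $E^u_*$ and $R'$ has image $E^s_*$.

\begin{definition}[Models and their solutions]
For $(R,R')\in\mathcal K$, put $A(\sigma)=\pi^+\Theta^u(\sigma)R$ and $B(t)=\pi^-\Theta^s(t)R'$. The corresponding \emph{model} is the pair of foliations of $U$ whose leaves through $z=(\sigma,c,t)$ are parametrized by
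\[
X^\tau(z)=(\sigma,\ c+A(\sigma)\tau,\ t+\tau),\qquad
Y^\varsigma(z)=(\sigma+\varsigma,\ c+B(t)\varsigma,\ t),
\]
with $\tau\in E^u$ and $\varsigma\in E^s$. A \emph{solution of degree $k$} on a ball $U'\subset U$ is a continuous function whose restriction to each leaf is a polynomial of degree at most $k$.
\end{definition}

We say that a sequence of pairs of foliations of $U$ \emph{converges} to a model if the tangent planes converge uniformly. The leaves of the $n$-th pair are then locally graphs over $t$, respectively $\sigma$. Let $X_n^\tau$ and $Y_n^\varsigma$ be the \emph{moves} along these leaves which increase $t$ by $\tau$, respectively $\sigma$ by $\varsigma$. Along $X_n^\tau$ the change in $\sigma$ tends to zero, so the slope of $c$ tends to $A(\sigma)$. Hence $X_n^\tau\to X^\tau$ locally uniformly, and likewise $Y_n^\varsigma\to Y^\varsigma$.

\begin{lemma}[Convergence to a model]\label{lem:model}
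Along any subsequence on which \eqref{eq:rotations} converges, the pairs $(\delta^{-n}\cW^u,\delta^{-n}\cW^s)$ converge on $U$ to the corresponding model.
\end{lemma}

\begin{proof}
The eigenvalues of $L$ are distinct, so the matrices $N_i(z)$ commute with $\Lambda_{n,j}$. Therefore
\[
\Lambda_{n,j+1}^{-1}F\Lambda_{n,j}(z)=z+\operatorname{Re}\sum_i\chi_i(\delta^nz)N_i(\Lambda_{n,j}z)z.
\]
This map is $O(\|\delta\|^n)$-close to the identity in $C^1(2U)$. Composing $n$ such maps, or their inverses, we find that
\[
T_n^\pm:=\Lambda_{n,\pm n}^{-1}F^{\pm n}\delta^n\longrightarrow\Id\quad\text{in }C^1(U).
\]
Since the foliations are $F$-invariant, $T_n^-$ carries $\delta^{-n}\cW^u$ to $\Lambda_{n,-n}^{-1}\cW^u$.

The point $\Lambda_{n,-n}T_n^-(\sigma,c,t)$ tends uniformly to $(\sigma,0,0)$. The unstable space there is the graph of a map $(a_n,\Theta_n)\colon E^u\to E^s\oplus E^c$, with $a_n$ bounded and $\Theta_n\to\Theta^u(\sigma)$. Its image under $\Lambda_{n,-n}^{-1}$ is the graph of
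\[
a_nL^{-2n}\ +\ \mu^{2n}\pi^+\Theta_nL^{-2n}\ +\ \nu^{-2n}L^{2n}\pi^-\Theta_nL^{-2n}.
\]
The first term tends to $0$ and the second to $A(\sigma)$. The third tends to $0$ because the moduli on $C^-$ are smaller than $\mu\nu$.

For $\cW^s$ we use $T_n^+$. With the analogous notation, the center components are
\[
\nu^{-2n}\pi^-\Theta_nL^{2n}\to B(t)
\qquad\text{and}\qquad
\mu^{2n}L^{-2n}\pi^+\Theta_nL^{2n}\to0,
\]
the last because the moduli on $C^+$ are larger than $\mu\nu$.
\end{proof}

\subsection{Short paths and compactness}
The next lemma is the only place where (ND) is used.

\begin{lemma}[Short paths]\label{lem:paths}
Suppose that a sequence of pairs of foliations converges to a model. For every $z\in U$ and $\ve>0$ there is a neighborhood $V$ of $z$ such that, for all large $n$, every point of $V$ is reached from $z$ by moves of the $n$-th pair whose parameters have total length at most $\ve$.
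\end{lemma}

\begin{proof}
Write $z=(\sigma,c,t)$ and first work in the model. Starting over $(\sigma',t)$, the successive moves $X^\tau,Y^\varsigma,X^{-\tau},Y^{-\varsigma}$ change only the center coordinate, by
\[
\bigl(A(\sigma')-A(\sigma'+\varsigma)\bigr)\tau+\bigl(B(t+\tau)-B(t)\bigr)\varsigma.
\]
Repeat these four moves with $-\varsigma$ in place of $\varsigma$. Add $Y^{\sigma'-\sigma}$ at the beginning and $Y^{\sigma-\sigma'}$ at the end. The resulting ten moves translate the center fiber over $(\sigma,t)$ by
\[
\bigl(2A(\sigma')-A(\sigma'+\varsigma)-A(\sigma'-\varsigma)\bigr)\tau.
\]
As $\sigma'-\sigma$, $\varsigma$, and $\tau$ range over arbitrarily small balls, these vectors span $C^+$. Otherwise some continuous function $\xi^+A$, with $\xi^+\ne0$, would have vanishing second differences near $\sigma$ and would be affine there. This contradicts (ND), because $R$ has image $E^u_*$. Exchanging the two foliations gives translations which span $C^-$.

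Choose such words whose translations form a basis of $E^c$. In the $i$-th word, multiply the parameter on which the translation depends linearly by $s_i\in[-1,1]$. Concatenate the words and finish with two moves $Y^{\varsigma_0},X^{\tau_0}$. There are at most $10d+2$ moves, so we can make the total length less than $\ve$.

In the model, the endpoint is a function of $(s,\varsigma_0,\tau_0)$ which maps a neighborhood of $0$ homeomorphically onto a neighborhood of $z$. The endpoint maps of the same words for the $n$-th pair are continuous and converge uniformly to it. By stability of the topological degree, their images contain a fixed neighborhood of $z$ for large $n$.
\end{proof}

\begin{lemma}[Compactness]\label{lem:compact}
Suppose that a sequence of pairs converges to a model. Let $w_n$ be locally uniformly bounded functions on a ball $U'\subset U$, smooth along the leaves of the $n$-th pair. Assume that their leafwise derivatives of order $k+1$, in the parameters $t$ and $\sigma$, tend uniformly to $0$. Then a subsequence converges locally uniformly to a solution of degree $k$.
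\end{lemma}

\begin{proof}
By interpolation, the first leafwise derivatives of $w_n$ are uniformly bounded on compact sets. Lemma~\ref{lem:paths} then gives $|w_n-w_n(z)|\le C\ve$ on a neighborhood of $z$ for all large $n$, with $C$ independent of small $\ve$. The Arzel\`a--Ascoli argument yields a continuous limit $w$ along a subsequence. The functions $\tau\mapsto w_n(X_n^\tau z)$ converge to $\tau\mapsto w(X^\tau z)$, so the latter is a polynomial of degree at most $k$. The same holds for $Y$.
\end{proof}

\subsection{Regularity for the models}

\begin{proposition}[Interior estimates]\label{prop:interior}
Solutions of degree $k$ on $U$ are smooth. For every $r$ and every ball $V\Subset U$ they satisfy
\[
\|w\|_{C^r(V)}\le C\sup_U|w|,
\]
where $C$ depends on $k,r,V$, but not on $w$ or on the model.
\end{proposition}

\begin{proof}
Fix balls $V\Subset U'\subset U$ and a vector $e\in E^c$. We claim that
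\begin{equation}\label{eq:bernstein}
\sup_V|\partial_ew|\le C\sup_{U'}|w|
\end{equation}
whenever both $w$ and $\partial_ew$ are solutions of degree $k$ on $U'$.

Suppose not. Since $\mathcal K$ is compact, there are a convergent sequence of models and such solutions $w_n$, with $|w_n|\le1$ and $M_n:=\sup_V|\partial_ew_n|\to\infty$. Put $g_n=\partial_ew_n/M_n$. Let $G\subset U'$ be the open set of points having a neighborhood on which the $g_n$ are uniformly bounded for large $n$. Then $V\subset G$.

Consider a compact segment in $U'$ which lies in a leaf of the limit model and meets $G$. On nearby leaf segments of the $n$-th model, $g_n$ is a polynomial of degree at most $k$ which is uniformly bounded on a subsegment of definite length. Thus the whole segment lies in $G$. By Lemma~\ref{lem:paths}, applied to the constant sequence equal to the limit model, $G$ is also closed in $U'$. Hence $G=U'$.

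By Lemma~\ref{lem:compact}, a subsequence of $g_n$ converges locally uniformly to some $g$ with $\sup_V|g|=1$. But $g_n=\partial_e(w_n/M_n)$ tends to $0$ as a distribution. This proves \eqref{eq:bernstein}.

Now let $w$ be any solution. Center translations preserve the model. Therefore the mollifications of $w$ in the variable $c$, and all their $c$-derivatives, are solutions on slightly smaller balls. Iterating \eqref{eq:bernstein} shows that $w$ is smooth in $c$, with the required bounds.

For fixed $\sigma$, the function $w(\sigma,c+A(\sigma)t,t)$ is a polynomial in $t$ of degree at most $k$. Locally, by Lagrange interpolation, its coefficients are linear combinations of finitely many functions $w(\sigma,c+A(\sigma)t_i,t_i)$, which are smooth in $c$. This bounds all $t$-derivatives of $w$ on compact sets. The $\sigma$-derivatives are bounded in the same way. Thus $\sum_i\partial_{z_i}^{2N}w$ is locally bounded by $C_N\sup|w|$ for every $N$, in real coordinates adapted to the splitting. Interior elliptic regularity finishes the proof.
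\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
Fix $K$, and choose $D$ with $\|\delta\|^{D+1}\le e^{-(K+2)}$. Put
\[
\ve_n=\inf_{\deg P\le D}\ \sup_{\delta^nU}|v-P|,
\]
and let $P_n$ attain the infimum. Since $|P_n|\le2\sup|v|$ on $\delta^nU$, all derivatives of $P_n$ are $O(\|\delta^{-1}\|^{Dn})$ there. Define
\[
w_n=\frac{(v-P_n)\circ\delta^n}{\ve_n+e^{-Kn}},
\]
so that $|w_n|\le1$ on $U$.

The leaves of $\cW^u$ in $U$ are graphs over $t$ with uniformly bounded derivatives, and $\delta^n$ contracts the parameter $t$ at least by the factor $\mu^{-n}$. Similarly, it contracts $\sigma$ at least by $\nu^n$. Hence the derivatives of order $k+1$ of $w_n$ along the rescaled leaves are at most
\[
C\,e^{Kn}\,\|\delta^{-1}\|^{Dn}\max(\mu^{-1},\nu)^{(k+1)n}.
\]
Fix $k$ so large that this tends to $0$.

By Lemmas~\ref{lem:model} and~\ref{lem:compact}, every subsequence of $w_n$ has a further subsequence converging locally uniformly to a solution $w$ of degree $k$ of some model, with $|w|\le1$. By Proposition~\ref{prop:interior}, for $j\ge1$ the Taylor polynomial of $w$ of degree $D$ approximates $w$ on $\delta^jU$ within $C_*e^{-(K+2)j}$. The constant $C_*$ does not depend on $w$ or $j$. Fix $j\ge 1$ with $C_*e^{-j}<1$. Then, for all large $n$,
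\[
\ve_{n+j}\le e^{-(K+1)j}\bigl(\ve_n+e^{-Kn}\bigr).
\]
It follows that $e^{Kn}\ve_n$ is bounded. The set $\delta^nU$ contains a ball about $0$ of radius comparable to $\|\delta^{-1}\|^{-n}$, and $K$ is arbitrary. So $v$ is formally smooth at $p$.\qed

\section{Propagation along strong leaves}\label{sec:propagation}

We prove Theorem~\ref{thm:propagation} for unstable discs; the stable case follows by considering $f^{-1}$. Let $x\in X$, and let $y$ lie in the unstable disc of radius $\rho$ about $x$. We transport a Taylor polynomial from $x$ to $f^{-n}x$, extend it a short distance along the leaves so as to reach $f^{-n}y$, and transport it forward again.

For a map $Q$ with values in $\R^m$, define
\[
(\cT^\pm Q)(z)=\Phi^\pm\bigl(f^{\mp1}z,\,Q(f^{\mp1}z)\bigr).
\]
Then $\cT^\pm v=v$. Let $H$ be the constant of Lemma~\ref{lem:calculus}(c). We will enlarge it, depending only on $f$ and $\Phi^\pm$. Let $\alpha\in(0,1]$ be a H\"older exponent of $v$, and fix an integer $k$.

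All estimates are for large $n$. The threshold for $n$, and the constants implicit in $\lesssim$, may depend on $k$ and on the auxiliary parameters $K,i,r,\ve$ below. They do not depend on $n$, $j$, $x$, or $y$.

\subsection{Step 1 (choosing coordinates)}
Write $E^{cs}=E^s\oplus E^c$. After replacing $f$ by an iterate, there are $\kappa<1$ and a continuous function $b\ge1$ such that
\[
\|Df|_{E^{cs}}\|\le\kappa b,\qquad \|(Df|_{E^u})^{-1}\|\le\kappa/b.
\]
Put $\vartheta=\kappa^{1/4}$ and $x_j=f^{-j}x$. Let $R_0$ be a small constant, and set $R_j=R_{j-1}/b(x_j)$. Consider the maps
\[
F_j(\zeta)=R_{j-1}^{-1}\exp_{x_{j-1}}^{-1}f\exp_{x_j}(R_j\zeta),\qquad 1\le j\le n.
\]
Their linear parts contract $E^{cs}$ by $\kappa$ and expand $E^u$ by $\kappa^{-1}$. Their nonlinear parts are $O(R_0)$ in each $C^r$ norm.

We apply the stable manifold theorem for sequences of maps, in the form given in \cite[Appendix~C]{BEFRH}, to $F_n,\dots,F_1$ followed by linear maps. For such a sequence, with $R_0$ small, it provides a smooth function $\psi$ from a ball of fixed radius in $E^{cs}(x_n)$ to $E^u(x_n)$, with $\psi(0)=0$ and $D\psi(0)=0$. Moreover, $\psi$ and all the maps $F_{j+1}\circ\dots\circ F_n\circ(\Id+\psi)$ are bounded in every $C^r$ norm, uniformly in $n$, $j$, and $x$.

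For $z\in E^{cs}(x_n)$ and $t\in E^u(x_n)$, define
\[
\Psi(z,t)=\exp_{x_n}\bigl(R_n(\vartheta^nz+\psi(\vartheta^nz)+\vartheta^nt)\bigr),
\qquad \gamma_j(z)=f^{n-j}\Psi(z,0).
\]
Norms of functions of $z$ are taken on the unit ball. In the chart $\exp_{x_j}$ we have
\begin{equation}\label{eq:gamma}
\|\gamma_j\|_{C^r}\lesssim\vartheta^n\qquad(0\le j\le n).
\end{equation}

In the coordinates $(z,t)$, unstable leaves are graphs $z=\zeta(t)$ over $|t|\le1$. Their slopes tend to $0$ as $n\to\infty$, by continuity of $E^u$. All derivatives of $\zeta$ and of $t\mapsto v(\Psi(\zeta(t),t))$ are bounded.

Choose $\rho$ so small that, for all $x$ and $j$, the map $f^{-1}$ contracts the unstable $\rho$-disc about $x_{j-1}$ at least by the factor $\kappa^{1/2}/b(x_j)$. Then $d(x_n,f^{-n}y)\lesssim R_n\vartheta^{2n}$, so
\begin{equation}\label{eq:target}
f^{-n}y=\Psi(z,t)\quad\text{with}\quad|z|+|t|\lesssim\vartheta^n.
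\end{equation}

\subsection{Step 2 (transporting the Taylor polynomial)}
Let $K$ be large. By Lemma~\ref{lem:taylor} there is a smooth map $P$ on $M$, with derivatives bounded uniformly in $x$, such that $|v-P|\lesssim d(x,\cdot)^K$. Put $Q_j=(\cT^-)^jP$.

By \eqref{eq:gamma} and Lemma~\ref{lem:calculus}(c), we have $|v-Q_j|\lesssim H^n\vartheta^{Kn}$ within distance $(\vartheta/H)^n$ of the image of $\gamma_j$. Also $|D^iQ_n|\lesssim H^{in}$. We interpolate between these bounds on unstable discs of radius $(\vartheta/H)^n$. If $K$ is large enough in terms of $k$, we obtain:
\begin{equation}\label{eq:contact}
\begin{gathered}
\text{on the image of $\gamma_n$, the derivatives of $v-Q_n$ along $\cW^u$}\\
\text{of order at most $k$ are $O(\vartheta^{kn})$.}
\end{gathered}
\end{equation}
Fix such a $K$, with also $H\vartheta^K\le\vartheta$.

\begin{lemma}[Tangential derivatives]\label{lem:tangential}
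For every $i\ge0$ there is a number $a_i$, independent of $r$, such that
\[
\|(D^iQ_j)\circ\gamma_j\|_{C^r}\lesssim e^{a_in}
\]
for all $r$ and $0\le j\le n$. Here $D^i$ is taken in the chart $\exp_{x_j}$.
\end{lemma}

\begin{proof}
Put $S_j=Q_j\circ\gamma_j-v(x_j)$. Since $v$ is H\"older, $\|S_j\|_{C^0}\lesssim\vartheta^{\alpha n}$. We have
\[
S_{j+1}=\Phi^-(\gamma_j,v(x_j)+S_j)-\Phi^-(x_j,v(x_j)).
\]
Split the right side into its linear part in $(\gamma_j,S_j)$ and a remainder. Lemma~\ref{lem:calculus}(b) gives
\[
\|S_{j+1}\|_{C^r}\le(H+C_r\vartheta^{\alpha n})\bigl(\|S_j\|_{C^r}+\|\gamma_j\|_{C^r}\bigr).
\]
Thus $\|S_j\|_{C^r}\lesssim(2H)^n$ for every $r$. The rate does not depend on $r$, so interpolation with the $C^0$ bound yields $\|S_j\|_{C^r}\lesssim\vartheta^{\alpha n/2}$ for every $r$. This proves the case $i=0$.

For $i\ge1$, differentiate $Q_{j+1}=\cT^-Q_j$. This expresses $(D^iQ_{j+1})\circ\gamma_{j+1}$ as a linear function of $(D^iQ_j)\circ\gamma_j$, plus a polynomial of degree at most $i$ in the derivatives of orders $1,\dots,i-1$. The coefficients are smooth functions of $(\gamma_{j+1},S_j)$. By the preceding estimates, they are exponentially close in every $C^r$ norm to bounded constants.

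Use the submultiplicative norm $\sum_{|\beta|\le r}\|\partial^\beta(\cdot)\|_{C^0}/\beta!$. For large $n$, the norms of the coefficients are bounded independently of $r$. The lemma follows by induction on $i$, iterating the recursion in $j$.
\end{proof}

\subsection{Step 3 (bounding the transverse derivatives)}
Let $q=Q_n\circ\Psi$, and put $q_\beta(z)=\partial_t^\beta q(z,0)$. The exponential bounds above can now be improved by using the leafwise smoothness of $v$.

\begin{lemma}[Subexponential bounds]\label{lem:subexp}
For $|\beta|\le k$, every $r$, and every $\ve>0$, we have $\|q_\beta\|_{C^r}\lesssim e^{\ve n}$.
\end{lemma}

\begin{proof}
We use induction on $|\beta|$. Let $\zeta$ describe the unstable leaf through $(z,0)$. By the chain rule,
\[
\partial_t^\beta\bigl[q(\zeta(t),t)\bigr]_{t=0}
=q_\beta(z)+\sum_{|\beta'|<|\beta|,\ |\beta''|\le k}
c_{\beta'\beta''}(z)\,\partial_z^{\beta''}q_{\beta'}(z).
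\]
The coefficients $c_{\beta'\beta''}$ are bounded; we never differentiate them. The left side is bounded, by \eqref{eq:contact} and leafwise smoothness. The inductive hypothesis therefore gives $\|q_\beta\|_{C^0}\lesssim e^{\ve n/2}$.

By Lemma~\ref{lem:tangential}, $\|q_\beta\|_{C^{r'}}\lesssim e^{a_{|\beta|}n}$ for every $r'$. Interpolating, with $r'$ large in terms of $r$ and $\ve$, proves the claim.
\end{proof}

\subsection{Step 4 (extending and returning)}
Define
\[
\tilde q(z,t)=\sum_{|\beta|\le k}q_\beta(z)\,t^\beta/\beta!.
\]
Consider the leaf through $(z,0)$, where $|z|\le\frac12$. Along this leaf, $\tilde q$ and $q$ have the same $k$-jet at $t=0$. By \eqref{eq:contact}, the $k$-jet of $v\circ\Psi-\tilde q$ at $t=0$ is $O(\vartheta^{kn})$. By Lemma~\ref{lem:subexp}, its derivatives of order $k+1$ along the leaf are $O(e^n)$. These leaves cover the region $|z|\le\frac14$, so Taylor's formula gives
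\[
|v\circ\Psi-\tilde q|\lesssim e^n\vartheta^{kn}
\qquad\text{for }|z|\le\tfrac14,\ |t|\lesssim\vartheta^n.
\]

Enlarge $H$ so that $H>\vartheta^{-2}\max b$. By \eqref{eq:target}, the map $\tilde Q=\tilde q\circ\Psi^{-1}$ approximates $v$ within $O(e^n\vartheta^{kn})$ on $B(f^{-n}y,H^{-n})$. It satisfies $|D^i\tilde Q|\lesssim(eH)^{in}$ for $i\ge1$.

By Lemma~\ref{lem:calculus}(c), the map $(\cT^+)^n\tilde Q$ approximates $v$ on $B(y,H^{-2n})$ within $O((eH)^n\vartheta^{kn})$, and its $i$-th derivatives are $O((eH^2)^{in})$. Replacing it by its Taylor polynomial of degree $k$ at $y$, we obtain
\[
e_k(y,r_n)\lesssim(eH)^n\vartheta^{kn},
\qquad r_n=\Bigl(\frac{\vartheta}{eH^2}\Bigr)^n.
\]
The numbers $H$ and $\vartheta$ do not depend on $k$, and $k$ is arbitrary. This proves Theorem~\ref{thm:propagation}.\qed

\section{Genericity of non-degenerate periodic points}

We will perturb a template at finitely many points. The following version of the usual construction of non-dense orbits ensures that their past orbits avoid the perturbation.

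\begin{lemma}[Avoiding a finite set]\label{lem:avoid}
Let $g$ be partially hyperbolic, and use a metric in which it contracts stable leaves by a factor $\theta<1$. Let $Z$ be a finite set of non-periodic points on distinct orbits. For all small $r$ and every $\tau\in Z$, there is $\sigma\in\cW^s(\tau)$, at leaf distance at most $r/2$ from $\tau$, such that $g^{-j}\sigma\notin B(Z,r)$ for all $j\ge1$.
\end{lemma}

\begin{proof}
Choose $T$ with $5\theta^T/(1-\theta^T)\le\frac12$. For small $r$, the first $T$ preimages of any point of $B(Z,20r)$ lie outside $B(Z,20r)$.

Put $y_0=\tau$ and $y_{j+1}=g^{-1}y_j$, except when $g^{-1}y_j\in B(Z,2r)$. In that case, obtain $y_{j+1}$ from $g^{-1}y_j$ by a jump of length $5r$ along its stable leaf, landing in $B(Z,7r)\setminus B(Z,2r)$. Jumps are at least $T$ steps apart.

The limit $\sigma=\lim g^jy_j$ exists. The leaf distance from $g^{-j}\sigma$ to $y_j$ is at most $\sum5r\theta^{j'-j}$, the sum being over jump times $j'>j$. This is always at most $6r$, and it is at most $r/2$ if $y_j\in B(Z,20r)$. Since $y_j\notin B(Z,2r)$ for $j\ge1$, the lemma follows.
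\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
\emph{Eigenvalues.}
Work near an element of $\mathcal P$. Let $p_g$ be the continuation of a hyperbolic periodic point, and let $\ell$ be twice its period. Perturbations near $p_g$ vary the derivative freely, apart from the constraint on the determinant in the volume-preserving case. So, for a residual set of $g$, the only relations $\prod\lambda_i^{k_i}=1$ with $k_i\in\Z$ are the trivial one and, in the volume-preserving case, those with $k_1=\dots=k_d$. Call such $g$ \emph{non-resonant}. They satisfy (NR). It suffices to prove residuality in a neighborhood of each non-resonant $f_0$.

\smallskip
\emph{Continuity of the templates.}
At $f_0$, eigenvalues which are not conjugate have distinct moduli. Hence $E^s_*$, $E^u_*$, and $C^\pm$ vary continuously near $f_0$, and we identify them with fixed spaces.

Consider the bundle map $Dg^\ell$ over the local stable leaf of $p_g$. Its resonances have the form $\lambda_i=\lambda_j\lambda^a$, where $\lambda^a$ is a nonempty product of eigenvalues on $E^s$. There are none at $f_0$, because $\dim(E^c\oplus E^u)\ge2$. Only products of bounded length can give a resonance, so there are none near $f_0$.

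Sternberg's construction for contractions \cite{Ste} now applies: one solves the conjugacy equation to a fixed finite order, and then takes a uniformly convergent limit of iterates. It gives a unique smooth trivialization $\mathcal H_g$ of $TM$ over this leaf, with base coordinate tangent to the identity and fiber map equal to the identity at $p_g$, in which $Dg^\ell$ becomes $(\sigma,w)\mapsto(L\sigma,Lw)$. By construction, $\mathcal H_g$ depends continuously on $g$.

For non-resonant $g$, the invariant monomials are powers of $z_1\cdots z_d$, which vanishes to second order along the $\sigma$-plane. So the chart \eqref{eq:normal} induces $\mathcal H_g$. We can thus use $\mathcal H_g$ to define $\Theta_g^u(\sigma)$ for all $g$ near $f_0$, and it is continuous in $(g,\sigma)$.

For a ball $O\subset E^s$ near $0$, let $\mathcal G(O)$ be the set of $g$ for which there are $e\in E^u_*$ and finitely many $\sigma_i\in O$ such that the points
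\begin{equation}\label{eq:span}
\bigl(\sigma_i,\ \pi^+\Theta^u_g(\sigma_i)e\bigr)
\end{equation}
affinely span $E^s\times C^+$. This set is open. If $g\in\mathcal G(O)$, then no map $\xi^+\pi^+\Theta_g^u|_{E^u_*}$ with $\xi^+\ne0$ is affine on $O$.

\smallskip
\emph{Density of $\mathcal G(O)$.}
Given $g$, view $O$ as a subset of $\cW^s(p_g)$. Choose a set $Z\subset O\setminus\{p_g\}$ of $\dim E^s+\dim C^++1$ points which lie on distinct orbits and affinely span $E^s$. For small $r$, Lemma~\ref{lem:avoid} gives nearby points $\sigma_i\in O$ which still span, and whose backward iterates avoid $B(Z,r)$. Their forward iterates converge to the orbit of $p_g$, and for small $r$ these also avoid $B(Z,r)$.

Let $h$ be a diffeomorphism close to the identity, supported in $B(Z,r)$ and fixing each $\sigma_i$. Put $g'=h\circ g$. Then $g'=g$ near the orbit of $p_g$, and the orbits of the $\sigma_i$ are unchanged. The derivative along the orbit of $\sigma_i$ changes only at the step arriving at $\sigma_i$. The trivialization at $\sigma_i$ depends on the future orbit, and the unstable space depends on the past. Hence, at $\sigma_i$,
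\[
\mathcal H_{g'}=\mathcal H_g,\qquad E^u_{g'}=Dh(\sigma_i)E^u_g.
\]

In this trivialization, take $Dh(\sigma_i)$ to be the shear defined by a small linear map $J_i\colon E^u\to C^+$. Such an $h$ can be chosen $C^\infty$-close to the identity. It can also be chosen volume-preserving, as the time-one map of a divergence-free vector field with prescribed linear parts. The template at $\sigma_i$ changes by $J_i$. For generic small $J_i$ and a fixed $e\ne0$, the points \eqref{eq:span} span. So $\mathcal G(O)$ is dense.

Intersect the sets $\mathcal G(O)$ over a countable basis of balls, and do the same for $\Theta^s$ using $g^{-1}$. The non-resonant elements of this residual set satisfy (NR) and (ND).

\smallskip
\emph{The set $\mathcal U$.}
Let $\mathcal U$ consist of the $C^1$-stably accessible elements of $\mathcal P$. Stable accessibility is $C^1$-dense in $\mathcal{PH}$, in both settings, by Dolgopyat and Wilkinson \cite{DW}. The set $\mathcal P$ is $C^1$-open. It is $C^1$-dense by the closing lemma \cite{PR} and the density of smooth diffeomorphisms among $C^1$ ones, which in the volume-preserving case is Avila's theorem \cite{Avi}. Hence $\mathcal U$ is $C^1$-open and dense.
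\end{proof}

\appendix
\section{Some estimates from calculus}

\begin{lemma}[Interpolation and composition]\label{lem:calculus}
In {\rm(a)} and {\rm(b)}, norms are taken on a fixed ball.
\begin{itemize}
\item[\rm(a)] For $r<r'$, we have $\|h\|_{C^r}\le C\|h\|_{C^0}^{1-r/r'}\|h\|_{C^{r'}}^{r/r'}$.
\item[\rm(b)] Suppose $G$ is smooth, $G(0)=0$, and $DG(0)=0$. If $\|S\|_{C^0}\le1$, then
\[
\|G\circ S\|_{C^r}\le C\|S\|_{C^0}\|S\|_{C^r},
\]
where $C$ depends only on $r$ and $\|G\|_{C^{r+2}}$.
\item[\rm(c)] There is $H\ge2\|Df^{\pm1}\|$, depending only on $f$ and $\Phi^\pm$, such that
\[
|(\cT^\pm)^nQ-v|\le H^n\,|Q-v|\circ f^{\mp n}.
\]
Moreover, if $a\ge1$ and $|D^iQ|\le C_ia^i$ for $i\ge1$, then $|D^i(\cT^\pm)^nQ|\le C_i'(aH^n)^i$, with $C_i'$ independent of $n$ and $a$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is the Landau--Kolmogorov inequality. It implies the standard bounds
\[
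\|hh'\|_{C^r}\lesssim\|h\|_{C^0}\|h'\|_{C^r}+\|h\|_{C^r}\|h'\|_{C^0},
\qquad \|D^2G\circ S\|_{C^r}\lesssim1+\|S\|_{C^r}.
\]
Apply these to $G(S)=\int_0^1(1-s)D^2G(sS)(S,S)\,ds$ to get (b).

The first assertion of (c) holds because $\Phi^\pm$ is Lipschitz. For the second, let $M_i(n)=\sup|D^i(\cT^\pm)^nQ|$. For suitable $H$, the chain rule bounds $M_i(n+1)$ by $(H/2)^iM_i(n)$ plus a linear combination of products of lower derivatives, each of total order at most $i$. By induction on $i$, these products are $O((aH^n)^i)$. Summing a geometric series gives the claim.
\end{proof}

\begin{lemma}[Taylor polynomials]\label{lem:taylor}
Suppose that $v$ is formally smooth on $X$. For every integer $K\ge1$ there are polynomials $P_x$ of degree at most $K$, with coefficients bounded uniformly in $x\in X$, such that
\[
|v(\exp_xz)-P_x(z)|\le C|z|^K\qquad(|z|\le1).
\]
If $X=M$, then $v$ is smooth.
\end{lemma}

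\begin{proof}
This is Campanato's argument. For dyadic $r$, choose $P_r$ of degree at most $D$ approximating $v\circ\exp_x$ within $Cr^{K+1}$ on the ball of radius $r$. The coefficients of degree $i$ of $P_r-P_{r/2}$ are $O(r^{K+1-i})$. Thus the coefficients of $P_r$ of degree $i\le K$ converge at this rate, and those of degree $i>K$ are $O(r^{K-i})$. Let $P_x$ be the limit of the part of degree at most $K$.

If $X=M$, work in a fixed chart. Convolve $v$ with a mollifier $\varphi_r$ at scale $r$ whose moments of orders $1,\dots,K$ vanish. The first assertion gives
\[
\|v*\varphi_r-v*\varphi_{r/2}\|_{C^i}\le Cr^{K-i}.
\]
Summing over dyadic $r$ shows that $v\in C^{K-1}$, for every $K$.
\end{proof}

\end{document}
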